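# A 4.74n lower bound for general Boolean circuits from separators of cubic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Boolean function computable in polynomial time requires more than 4.74n gates over the full binary basis, with no restriction on depth or fan-out. The best previous bound in the literature is 4n − O(log n). The main step is a new separator theorem for cubic graphs. It also lowers the best upper bound on their pathwidth and bisection width from about 0.1398N to 0.1336N.

## 1. Introduction

A *circuit* is an acyclic network of gates, each computing an arbitrary Boolean function of at most two arguments. Its size is its number of gates. A *nondeterministic* circuit has additional inputs, and it accepts x if some setting of those inputs gives output 1.

Proving size lower bounds for functions in P is a central open problem. The successive records are:

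| Bound | Source |
|---|---|
| 3n − o(n) | Blum, 1984 [2] |
| (3 + 1/86)n − o(n) | Find, Golovnev, Hirsch and Kulikov, 2016 [5] |
| 3.1n − o(n) | Li and Yang, 2022 [11] |
| 4n − O(log n) | Mishra and Santhanam, 2026 [15] |

The 5n − o(n) bound of [10] applies only when parity gates are forbidden. Bounds for larger classes such as E^NP concern a different problem.

**Theorem 1.** There is a polynomial-time computable family $f_n:\{0,1\}^n\to\{0,1\}$ such that every circuit for $f_n$, even a nondeterministic one, has at least $4.7425n-O(\log n)$ gates.

To state the separator theorem, let G be a multigraph with edge set E. A loop counts twice at its vertex. A set $\sigma\subseteq E$ *splits* a vertex if that vertex meets both $\sigma$ and $\bar\sigma=E\setminus\sigma$. The split vertices form a separator, and $\operatorname{sp}(\sigma)$ denotes their number. Adding or removing one edge changes sp by at most 2.

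A *half-turn* of length L is a sequence $\sigma_0,\dots,\sigma_L=\bar\sigma_0$ in which consecutive sets differ in at most one edge. Its *width* is $\max_i\operatorname{sp}(\sigma_i)$. Thus a half-turn moves a separator in small steps until its two sides have changed places.

**Theorem 2.** Every cubic multigraph on N vertices has a half-turn of width at most $0.1336N+O(1)$ and length $O(N)$.

**Corollary 3.** Every N-vertex graph of maximum degree 3 has pathwidth and bisection width at most $0.1336N+O(1)$.

The coefficient in Corollary 3 was 1/6 for twenty years [6, 16]. Gaspers [7] recently lowered it to 0.13982…, the constant that Lichev and Mitsche [13] had obtained for random cubic graphs. We do not reach the value 0.1322 conjectured in [7].

### Method and credit

We start from the Separate, Measure and Conquer method of Gaspers and Sorkin [8]. They remove vertices of degree at most two and branch on a small separator of the remaining cubic graph, so that the instance falls into independent halves. They drag the separator to keep it balanced, and a penalty term in their measure accounts for the balance.

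We apply this idea to the wires of a circuit. Independent halves give a product set of accepted inputs. If the separator can be dragged through a narrow half-turn, then at some moment both factors are large. A sumset extractor admits no such product set.

The counting argument follows known arguments for read-once branching programs [3, 12]. Separators and sumsets are also combined in [9]. Gaussian labels on sparse graphs come from [4, 7, 13, 14]. I also recall an informal Lean development, which I attribute to S. Schlesinger but have not verified, that combines cutwidth, rectangle-free functions and Gaussian edge labels to reach about 4.56n. I therefore claim no novelty for the reduction in Section 2 or for the labels themselves. With the bound of [7], that reduction gives about 4.576n.

The new contribution is a way to transfer local improvements of a Gaussian separator from the 3-regular tree to every cubic graph. We measure a separator by its size plus a penalty for each edge on which it disagrees with the Gaussian labels. The optimum of this measure is submodular, which makes graphs of large girth the worst case (Section 4). The optimal separator may jump as the labels vary, but the penalty pays for crossing the one jump that we cannot avoid (Section 3).

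## 2. From half-turns to circuit lower bounds

We use the following theorem of Li [12]. For every constant $\varepsilon>0$ there are a constant c and a polynomial-time computable family $f_n:\mathbb F_2^n\to\{0,1\}$ such that $f_n(X+Y)$ is $\varepsilon$-close to uniform whenever X and Y are independent and each has min-entropy at least $c\log n$.

Take $\varepsilon=1/4$, $k=\lceil c\log n\rceil$ and $K=2^k$. For large n:

* **(F1)** $f_n$ accepts at least a quarter of all inputs.
* **(F2)** $f_n$ is not constant on any sumset $P+P'$ with $|P|,|P'|\ge K$.

In this section we assume Theorem 2.

**Lemma 4.** Let H be a connected graph of maximum degree at most 3, with $m\ge2$ edges and cycle rank $\mu=m-|V(H)|+1$. Then H has a half-turn of width at most $0.2672\mu+O(\log m)$ and length $O(m^2)$.

*Proof.* The edges of a subcubic tree can be ordered so that every prefix splits $O(\log m)$ vertices. Indeed, a centroid divides the edges into at most three subtrees, each with at most two thirds of the edges. Order these recursively and concatenate the orders. The same bound holds for a tree plus one edge, which settles the case $\mu\le1$.

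For $\mu\ge2$, repeatedly delete leaves and then suppress the vertices of degree 2. This gives a cubic multigraph G with $2\mu-2$ vertices. Each edge of G corresponds to a *piece* of H, consisting of a suppressed path and the trees hanging from it. A piece is a tree or a tree plus one edge, and different pieces share only vertices of G.

Follow a half-turn of G. Whenever it changes an edge, change the edges of the corresponding piece one at a time, in the order above. This splits only $O(\log m)$ additional vertices. ∎

**Proof of Theorem 1.** Take a nondeterministic circuit for $f_n$ and delete all nodes with no path to the output. Suppose that s gates and $n'$ of the n ordinary inputs remain. We may assume $s\le5n$.

We have $n-n'<2k$. Otherwise, starting from an accepted input and varying two disjoint sets of k missing variables would contradict (F2). By (F1), the set $\mathcal A\subseteq\{0,1\}^{n'}$ of accepted assignments has size at least $2^{n-2k-2}$.

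*The graph.* Replace each node u with d outgoing wires by a path $u,u_1,\dots,u_d$, and let the i-th wire leave from $u_i$. The resulting undirected graph H is connected and subcubic, with $O(n)$ edges. The replacement preserves cycle rank, so
$$\mu\le 2s-(s+n')+1\le s-n+2k .$$

Give each edge a Boolean value, and impose the natural constraint at each vertex:

* an ordinary input equals the value on its edge;
* the edges at a vertex $u_i$ have equal values;
* a gate computes its function, and the output gate computes 1.

Nondeterministic inputs are unconstrained. An assignment belongs to $\mathcal A$ exactly when some edge values satisfy all the constraints.

*The cuts.* Take the half-turn from Lemma 4, of width w and length L. Convert each edge set $\sigma_j$ into a vertex set $S_j$ as follows. A vertex of degree 3 belongs to $S_j$ if at least two of its edges belong to $\sigma_j$. Any other vertex follows one fixed incident edge.

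Then $S_L=\bar S_0$, and consecutive sets differ in at most two vertices. Each edge of the cut $\delta(S_j)$ disagrees with one of its ends. That end is split, and it disagrees with no other edge. Hence $|\delta(S_j)|\le w$.

*Branching on a cut.* Let S be a vertex set and $\alpha$ an assignment to $\delta(S)$. Let $A(S,\alpha)$ be the set of assignments to the ordinary inputs in S that extend, consistently with $\alpha$, to satisfy all constraints in S. The two sides interact only through $\alpha$, so
$$A(S,\alpha)\times A(\bar S,\alpha)\subseteq\mathcal A .$$
After padding with zeros, this product is a sumset. By (F2), one of its factors has fewer than K elements.

*Counting.* Fix $x\in\mathcal A$ and edge values witnessing it. Call S *small* if $|A(S,\alpha)|<K$, where $\alpha$ is the restriction of these values to $\delta(S)$. For every S, at least one of S and $\bar S$ is small.

After complementing the whole sequence if necessary, $S_0=\bar S_L$ is small. Let $j\ge0$ be least such that $\bar S_{j+1}$ is small. Then $S_j$ is small too. Consequently x is determined by:

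* whether we complemented, and the index j;
* the values on $\delta(S_j)\cup\delta(S_{j+1})$, a set of at most $w+6$ edges;
* one element from each of two sets of size less than K;
* the at most two inputs in $S_{j+1}\setminus S_j$.

Thus $2^{n-2k-2}\le 2L\cdot2^{w+6}\cdot K^2\cdot4$. It follows that
$$n-O(\log n)\le w\le0.2672(s-n)+O(\log n).$$
Since $1+1/0.2672>4.7425$, the theorem follows. ∎

## 3. A penalized measure gives a half-turn

Put
$$\rho=\frac{1+2\sqrt2}{4},\qquad q=\frac{\arccos\rho}{\pi}=0.093567\ldots,\qquad\beta=2q .$$
For a cubic multigraph G and sets $\sigma,\tau\subseteq E$, define
$$W(\sigma,\tau)=\operatorname{sp}(\tau)+\beta|\sigma\triangle\tau|,\qquad \Phi_G(\sigma)=\min_\tau W(\sigma,\tau).$$

The function W is submodular:
$$W(\sigma\cap\sigma',\tau\cap\tau')+W(\sigma\cup\sigma',\tau\cup\tau')\le W(\sigma,\tau)+W(\sigma',\tau').\tag{1}$$
For the penalty this holds edge by edge. The indicator that v is split equals $[v\text{ meets }\tau]+[v\text{ meets }\bar\tau]-1$, and both brackets are submodular. Taking $\tau,\tau'$ to be minimizers in (1) shows that $\Phi_G$ is submodular as well.

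Sections 4 and 5 prove the following.

**Proposition 5.** For every $\varepsilon>0$ there is a constant D with this property. Every cubic multigraph G on N vertices carries random labels $(Y_e)_{e\in E}$, which are linear combinations of independent standard normals $(Z_h)_{h\in E}$, such that:

* **(a)** each $Y_e$ has variance 1, and each $Z_h$ occurs in at most D labels;
* **(b)** if $e,e'$ share a vertex, then for every real t the probability that exactly one of $Y_e,Y_{e'}$ exceeds t is at most $q+\varepsilon$;
* **(c)** $\mathbb E\,\Phi_G(\{e:Y_e>0\})\le0.13359N$.

**Proof of Theorem 2.** Let $J=2\cdot10^6$ and $\varepsilon=1/J$. We may assume that N is large. Recall that $|E|=3N/2$.

We use one concentration fact. Suppose that a function of the labels changes by $O(1)$ when the label of one edge changes. By (a) and the Efron–Stein inequality, its variance is $O(N)$. Hence any fixed number of such functions are simultaneously within $o(N)$ of their means with probability $1-o(1)$. The same holds for functions of two independent copies of the labels.

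**Step 1: a slowly moving family of separators.** For $\alpha\ge0$ put
$$W_\alpha(\sigma,\tau)=W(\sigma,\tau)+\alpha|\tau|,\quad \Phi_\alpha(\sigma)=\min_\tau W_\alpha(\sigma,\tau),\quad m(\alpha)=\mathbb E\,\Phi_\alpha(\{e:Y_e>0\}).$$
Let $\eta=\varepsilon^2$. Every increment $m(\alpha+\eta)-m(\alpha)$ lies in $[0,\eta|E|]$. By telescoping, some $\alpha\in\{\eta,2\eta,\dots,J\eta\}$ satisfies
$$2m(\alpha)-m(\alpha-\eta)-m(\alpha+\eta)\le\eta|E|/J=1.5\varepsilon^3N.\tag{2}$$
Fix this $\alpha$, and note that $\alpha\le\varepsilon$.

Let $Y'$ be an independent copy of Y, and let $M=2J^3$. For i modulo 2M, set
$$\sigma_i=\{e:\cos(\pi i/M)Y_e+\sin(\pi i/M)Y'_e>0\}.$$
All the $\sigma_i$ have the same distribution. Also $\sigma_{i+M}=\bar\sigma_i$ almost surely, and $\mathbb E|\sigma_i\triangle\sigma_{i+1}|=|E|/M$. By concentration we can fix an outcome in which, for all i and all $\alpha'\in\{\alpha-\eta,\alpha,\alpha+\eta\}$,
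$$|\sigma_i\triangle\sigma_{i+1}|\le\varepsilon^3N,\qquad|\Phi_{\alpha'}(\sigma_i)-m(\alpha')|\le\varepsilon^3N .$$

Let $\tau_i$ minimize $W_\alpha(\sigma_i,\cdot)$. Then
$$W(\sigma_i,\tau_i)\le m(\alpha)+\varepsilon^3N\le w_0:=m(0)+2\varepsilon N.\tag{3}$$

We claim that consecutive minimizers are close. Put $I=\tau_i\cap\tau_{i+1}$ and $U=\tau_i\cup\tau_{i+1}$. By (1) and the minimality of $\tau_i$, each of $W_\alpha(\sigma_i,I)$ and $W_\alpha(\sigma_i,U)$ is at most
$$W_\alpha(\sigma_i,\tau_{i+1})\le m(\alpha)+2\varepsilon^3N .$$
Use I as a candidate at parameter $\alpha+\eta$, and U at parameter $\alpha-\eta$:
$$m(\alpha+\eta)\le m(\alpha)+3\varepsilon^3N+\eta|I|,\qquad m(\alpha-\eta)\le m(\alpha)+3\varepsilon^3N-\eta|U|.$$
Adding these inequalities and applying (2) gives
$$|\tau_i\triangle\tau_{i+1}|=|U|-|I|\le8\varepsilon N.\tag{4}$$

**Step 2: choosing where to jump.** The difference $\operatorname{sp}(\tau_i)-\operatorname{sp}(\tau_{i+M})$ is negated when i increases by M. By (4), it changes by at most $32\varepsilon N$ in each step. So we can fix an i for which its absolute value is at most $16\varepsilon N$.

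Put $A=\tau_{i+M}$, $B=\bar\tau_i$ and $T=A\triangle B$. Complementing both arguments preserves W. Hence (3) bounds both $W(\sigma_{i+M},A)$ and $W(\sigma_{i+M},B)$ by $w_0$. The triangle inequality gives
$$\operatorname{sp}(A)+\operatorname{sp}(B)+\beta|T|\le2w_0 .$$
Since $\beta=2q$, our choice of i yields
$$\max\{\operatorname{sp}(A),\operatorname{sp}(B)\}\le w_0-q|T|+8\varepsilon N.\tag{5}$$

**Step 3: crossing the jump.** Draw fresh labels Y. Let $A_t$ agree with B on the edges with $Y_e>t$, and with A on all other edges. Write $p=\Pr[Y_e>t]$.

Consider a vertex v with j incidences in T. If the labels of those edges all lie on the same side of t, then $A_t$ agrees at v with A or with B. The remaining event is impossible for $j\le1$. By (b), it has probability at most $q+\varepsilon$ for $j=2$. For $j=3$ it has probability at most $\frac32(q+\varepsilon)$, because it separates exactly two of the three pairs. Therefore
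$$\Pr[A_t\text{ splits }v]\le(1-p)[A\text{ splits }v]+p[B\text{ splits }v]+\tfrac j2(q+\varepsilon).$$
The numbers j sum to $2|T|$. Summing over v and using (5), we obtain
$$\mathbb E\operatorname{sp}(A_t)\le w_0+10\varepsilon N .$$

Choose thresholds $\infty=t_0>\dots>t_J=-\infty$ that divide the line into intervals of Gaussian measure $\varepsilon$. By concentration, there is an outcome in which each $A_{t_j}$ splits at most $w_0+11\varepsilon N$ vertices and consecutive sets differ in at most $2\varepsilon N$ edges.

Now follow the sequence
$$\tau_i,\ \tau_{i+1},\ \dots,\ \tau_{i+M}=A_{t_0},\ A_{t_1},\ \dots,\ A_{t_J}=\bar\tau_i,$$
changing one edge at a time between consecutive sets. This is a half-turn of length $O(N)$. Its width is at most
$$w_0+16\varepsilon N=m(0)+18\varepsilon N\le0.1336N,$$
by (c). ∎

## 4. Proof of Proposition 5

### 4.1 Labels on a cover

Fix a large integer R. Let $\varphi:\tilde G\to G$ be a finite covering of girth greater than $4R+20$, and let $\kappa$ be its number of sheets. Such coverings exist because free groups are residually finite.

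Measure distances between edges in the line graph. For edges $e,h$ of $\tilde G$, put
$$\xi_e(h)=\begin{cases}2^{-\operatorname{dist}(e,h)/2}/\sqrt{2R+1}&\text{if }\operatorname{dist}(e,h)\le R,\\0&\text{otherwise.}\end{cases}$$
There are $2^{j+1}$ edges at distance j from e, for $1\le j\le R$. So $\xi_e$ is a unit vector. Define $\tilde Y_e=\sum_h\xi_e(h)\tilde Z_h$, using independent standard normals $\tilde Z_h$.

For edges at distance $j\le5$, the covariance depends only on j and R, and is the same as on the 3-regular tree. As $R\to\infty$, the covariance on the tree tends to
$$\rho_j=2^{-j/2}\left(1+\frac{j}{2\sqrt2}\right).\tag{6}$$
To see this, consider the path joining the two edges. Each of the two branches beyond its ends contributes $2^{-j/2}/(2R+1)$ per level to the inner product. Each of its j side branches contributes $2^{-(j+1)/2}/(2R+1)$ per level. Each branch has $R-O(j)$ contributing levels. Note that $\rho_1=\rho$.

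### 4.2 Labels on G

For edges $e,h$ of G, choose a lift $\tilde e$ of e and put
$$x_e(h)=\Big(\sum_{\tilde h\in\varphi^{-1}(h)}\xi_{\tilde e}(\tilde h)^2\Big)^{1/2},\qquad Y_e=\sum_hx_e(h)Z_h .$$
By unique path lifting, $x_e$ does not depend on the chosen lift. It is a unit vector supported within distance R of e, which proves (a).

Applying Cauchy–Schwarz in each fibre gives
$$\operatorname{Cov}(Y_{\varphi(e)},Y_{\varphi(e')})\ge\operatorname{Cov}(\tilde Y_e,\tilde Y_{e'})\quad\text{for all }e,e'\in E(\tilde G).\tag{7}$$

For (b), the variables $U=(Y_e+Y_{e'})/2$ and $V=(Y_e-Y_{e'})/2$ are independent centred Gaussians. Up to a null set, the event in (b) is $|U-t|<|V|$. Its probability is largest at $t=0$, where it equals $\arccos(\operatorname{Cov}(Y_e,Y_{e'}))/\pi$. By (6) and (7), this is at most $q+\varepsilon$ for large R.

### 4.3 The cover is the worst case

Write $\sigma=\{e:Y_e>0\}$ and $\tilde\sigma=\{e:\tilde Y_e>0\}$.

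**Lemma 6.** $\kappa\,\mathbb E\,\Phi_G(\sigma)\le\mathbb E\,\Phi_{\tilde G}(\varphi^{-1}\sigma)\le\mathbb E\,\Phi_{\tilde G}(\tilde\sigma)$.

*Proof.* For the first inequality we sort the fibres, as in [18]. Given $\tilde\tau\subseteq E(\tilde G)$, let $n_e$ count the lifts of e in $\tilde\tau$. Put $\tau^i=\{e:n_e\ge i\}$ for $1\le i\le\kappa$.

A vertex v is split by exactly $\max_{e\ni v}n_e-\min_{e\ni v}n_e$ of these sets. At least this many lifts of v are split by $\tilde\tau$. Moreover, $\sum_i|\sigma\triangle\tau^i|=|\varphi^{-1}\sigma\triangle\tilde\tau|$. Hence
$$\kappa\,\Phi_G(\sigma)\le\sum_iW(\sigma,\tau^i)\le W(\varphi^{-1}\sigma,\tilde\tau).$$
Now minimize over $\tilde\tau$.

The second inequality is the submodular form of Slepian's inequality [17]; we include the proof. Compose the multilinear extension of $\Phi_{\tilde G}$ coordinatewise with $y\mapsto1/(1+\exp(-ay))$, and call the result $F_a$. Submodularity gives $\partial_e\partial_{e'}F_a\le0$ for $e\ne e'$.

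Take Y and $\tilde Y$ independent, and set $X^u=\sqrt u\,(Y\circ\varphi)+\sqrt{1-u}\,\tilde Y$. All variances equal 1, so Gaussian integration by parts gives
$$\frac{d}{du}\mathbb EF_a(X^u)=\frac12\sum_{e\ne e'}\big[\operatorname{Cov}(Y_{\varphi(e)},Y_{\varphi(e')})-\operatorname{Cov}(\tilde Y_e,\tilde Y_{e'})\big]\,\mathbb E\,\partial_e\partial_{e'}F_a(X^u).$$
By (7), this is nonpositive. Integrate over $u\in[0,1]$ and let $a\to\infty$. ∎

### 4.4 Local improvements on the cover

We bound $\Phi_{\tilde G}(\tilde\sigma)$ by exhibiting one candidate, built from helpful moves in the spirit of [13, 16]. Call an edge *odd at v* if the sign of its label differs from the signs of both other edges at v. A split vertex has exactly one odd edge.

There are two types of *move*.

* **Type I** is a single edge. It is odd at one end, its *tip*. Its other end, the *base*, is split, but the edge is not odd there.
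* **Type II** arises at an unsplit vertex, its *base*, exactly two of whose edges are odd at their other ends. The move consists of these two edges, and their other ends are its *tips*.

Distinct moves are edge-disjoint and have distinct tips. A move is *blocked* if one of its tips is the base of another move. That other move must have type I, since tips are split.

Change the membership in $\tilde\sigma$ of every edge in an unblocked move. At each tip of such a move only the odd edge changes, so the tip becomes unsplit. The only vertices that can become newly split are bases of type II. Thus sp falls by at least the number of unblocked moves. Each move incurs a penalty of $\beta$ or $2\beta$, according to its type.

As $R\to\infty$, the probabilities of these local sign patterns converge to their values for the Gaussian process on the tree with covariances (6). The convergence is uniform in G. For that process, define the following expected numbers per vertex:

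* $P_1$ and $P_2$ count moves of types I and II;
* $C_1$ and $C_2$ count pairs consisting of a move of type I or II, respectively, and a move blocking it.

A vertex is split with limiting probability $3q/2$. Lemma 6 now gives
$$\frac{\mathbb E\,\Phi_G(\sigma)}N\le\frac{3q}2-(1-\beta)(P_1-C_1)-(1-2\beta)(P_2-C_2)+o_R(1).\tag{8}$$

**Lemma 7.** $P_1>0.00614$, $\;C_1<0.000444$, $\;P_2>0.00401$ and $C_2<0.000587$.

By this lemma, the main term of (8) is less than
$$0.140352-0.81286\cdot0.005696-0.62572\cdot0.003423<0.133581 .$$
Choosing R large proves (c). It remains to prove Lemma 7.

## 5. Proof of Lemma 7

### 5.1 Coordinates

Put $\lambda=1+2\sqrt2$, $\ell=\lambda+1$ and $\theta=2+\sqrt2$. We use the same letter for an edge of the tree and its label. By (6), $\rho_1=\lambda/4$ and $\rho_2=\theta/4$.

Almost surely, every edge e satisfies
$$\lambda e=\text{the sum of the four edges adjacent to }e,\tag{9}$$
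because the difference has variance $\lambda^2-8\lambda\rho_1+4+4\rho_1+8\rho_2=0$.

Fix a root edge r, and let $y,y'$ be the other edges at one of its ends. Each vertex has two edges leading away from r. Call $\theta$ times their difference the *increment* of that vertex.

The variables r, $\lambda r-2(y+y')$ and all increments are independent standard normals. Indeed, (6) shows that their variances are 1 and that the first two are uncorrelated. Each increment is uncorrelated with the other variables by symmetry of the tree. Through (9), these coordinates determine the labels, working outward from r. Each event below is a polyhedral cone in these coordinates.

### 5.2 The Gaussian measure of a cone

Let $g_1,\dots,g_k\in\mathbb R^k$ have absolute determinant $\Delta>0$. Let $\gamma$ be the standard Gaussian measure of the cone they generate. Integration along rays gives
$$\gamma=c_k\Delta\;\mathbb E\Big\|\sum_i\omega_ig_i\Big\|^{-k},\qquad c_k=\frac{\Gamma(k/2)}{2\pi^{k/2}(k-1)!},$$
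where $\omega$ is uniform on the probability simplex. In particular,
$$c_4=\frac1{12\pi^2},\qquad c_5=\frac1{64\pi^2},\qquad c_6=\frac1{120\pi^3}.$$

For a lower bound, rescale the generators to unit length. Use $\mathbb E\,\omega_i\omega_j=(1+\delta_{ij})/(k(k+1))$ and apply Jensen's inequality to the squared norm. This gives
$$\gamma\ge\frac{c_k\Delta}{\Pi\,Q^{k/2}},\qquad\Pi=\prod_i\|g_i\|,\quad Q=\frac{k+\|S\|^2}{k(k+1)},\quad S=\sum_i\frac{g_i}{\|g_i\|}.\tag{10}$$

For an upper bound, take a vector u with $\|u\|\le1$ and all $\langle u,g_i\rangle>0$. Rescale the generators so that these inner products equal 1. Every convex combination then has norm at least 1, so
$$\gamma\le\frac{c_k\Delta}{\prod_i\langle u,g_i\rangle}.\tag{11}$$

We also use the standard staircase triangulation of a product of two simplices. Index the vertices of the product by pairs $(i,j)$. The monotone lattice paths from the first pair to the last give simplices of equal volume that triangulate the product.

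### 5.3 Moves of type I

Let e be the edge of the move. Let $a,b$ be the other edges at its tip, and $c,d$ the other edges at its base. For a given tip there are three choices of e, two signs, and two ways to name each of the two pairs. Hence
$$P_1=24\Pr[e>0,\ a\le b<0,\ c<0].$$
By (9), $d=\lambda e-a-b-c$ is automatically positive on this event.

Use the coordinates $(e,\ \lambda e-2(a+b),\ \theta(b-a),\ \theta(d-c))$. The four extreme rays come from $e=1$, from $a=b=-\frac12$, from $a=-1$, and from $c=-1/(2\theta)$, with the other free variables zero. Their generators are
$$(1,\lambda,0,\theta\lambda),\quad(0,2,0,\theta),\quad(0,2,\theta,\theta),\quad(0,0,0,1).$$
Here $\Delta=2\theta$, $\Pi<282.5$ and $S\approx(0.0732,1.1685,0.6533,3.4732)$, which gives $Q<0.8931$. By (10),
$$P_1\ge\frac{24\cdot2\theta}{12\pi^2\cdot282.5\cdot0.8931^2}>0.00614 .$$

### 5.4 Blocked moves of type I

Suppose in addition that b is odd at its other end, where the remaining edges satisfy $a'\ge b'>0$. Equation (9) gives $a=\lambda b-e-a'-b'$, so $a<b$ automatically. Thus
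$$C_1=48\Pr[e>0,\ b<0,\ c<0,\ a'\ge b'>0].$$

Append the coordinate $\theta(a'-b')$. The rays from $e=1$, $\;b=-1/\ell$, $\;a'=b'=\frac12$, $\;a'=1$ and $c=-1/(2\theta)$ have generators
$$(1,\lambda+2,\theta,\theta\ell,0),\quad(0,2,2,\theta,0),\quad(0,2,\theta,\theta,0),\quad(0,2,\theta,\theta,\theta),\quad(0,0,0,1,0).$$
Their absolute determinant is $2\sqrt2\,\theta<9.657$.

Take $u=(0,0.32,0.40,0.85,0.12)$, which has norm less than 1. Its inner products with the generators are at least 17.24, 4.34, 4.90, 5.31 and 0.85. Their product exceeds 1654. By (11),
$$C_1\le\frac{48\cdot9.657}{64\pi^2\cdot1654}<0.000444 .$$

### 5.5 Moves of type II

Let $e_1,e_2$ be the edges of the move, and let r be the third edge at its base. Let $a_i,b_i$ be the other edges at the tip of $e_i$. Consider the event
$$e_i>0,\quad a_i\le b_i<0\qquad(i=1,2).\tag{12}$$

Put $t=e_1+e_2+r$. Equation (9) gives $t=\ell e_i-a_i-b_i>0$. On the section $t=1$, write $x_i=\ell e_i$ and $z_i=\theta(b_i-a_i)$. Up to boundaries, (12) says that each $(x_i,z_i)$ lies in the triangle with ordered vertices
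$$(1,0),\quad(0,0),\quad(0,\theta).$$

On this section $r=1-(x_1+x_2)/\ell>0$, and the two edges beyond r sum to $\ell r-1>0$. So the base is unsplit and r is not odd at its other end. Hence $P_2$ is $3\cdot2\cdot4=24$ times the probability of (12).

With root r, the standard coordinates on the section are
$$\Big(1-\frac{x_1+x_2}{\ell},\ \ \lambda-\frac{(\lambda+2)(x_1+x_2)}{\ell},\ \ \frac{x_1-x_2}{\sqrt2},\ \ z_1,\ \ z_2\Big).\tag{13}$$
Let $g_{ij}$ be the value of (13) at the i-th vertex of the first triangle and the j-th vertex of the second. To four decimals:

| Generator | Coordinates | Norm |
|---|---|---|
| $g_{11}$ | (0.5858, 1.4142, 0, 0, 0) | 1.5307 |
| $g_{12}$ | (0.7929, 2.6213, 0.7071, 0, 0) | 2.8284 |
| $g_{13}$ | (0.7929, 2.6213, 0.7071, 0, θ) | 4.4336 |
| $g_{22}$ | (1, λ, 0, 0, 0) | 3.9569 |
| $g_{23}$ | (1, λ, 0, 0, θ) | 5.2263 |
| $g_{33}$ | (1, λ, 0, θ, θ) | 6.2426 |

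To obtain $g_{ji}$ from $g_{ij}$, negate the third coordinate and swap the last two. The staircase triangulation gives six cones, each with $\Delta=2\theta$.

* Two are congruent to the cone of the path 11, 12, 13, 23, 33. It has $\Pi<626.3$ and $S\approx(1.1934,3.7877,0.4095,0.5469,1.9703)$. Thus $Q<0.8374$ and $\Pi Q^{5/2}<402$.
* Four are congruent to the cone of the path 11, 12, 22, 23, 33. It has $\Pi<559$ and $S\approx(1.2673,4.1640,0.2500,0.5469,1.2002)$. Thus $Q<0.8583$ and $\Pi Q^{5/2}<381.6$.

By (10),
$$P_2\ge\frac{24\cdot2\theta}{64\pi^2}\Big(\frac2{402}+\frac4{381.6}\Big)>0.00401 .$$

### 5.6 Blocked moves of type II

Suppose in addition that $b_1$ is odd at its other end, where the remaining edges satisfy $a'\ge b'>0$. The choice of the blocked tip and the order of $a',b'$ raise the multiplicity from 24 to 96.

As before, $a_1=\lambda b_1-e_1-a'-b'$. Hence $t=(\ell+1)e_1-\ell b_1+a'+b'$. Append $z'=\theta(a'-b')$ to (13). On the section $t=1$, the triple $(x_1,z_1,z')$ ranges over the tetrahedron with vertices
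$$(2\sqrt2-2,\ 2-\sqrt2,\ 0),\quad(0,2,0),\quad(0,\theta,0),\quad(0,\theta,\theta).$$
The pair $(x_2,z_2)$ ranges over the same triangle as before. The staircase triangulation gives ten cones, each with $\Delta=8$.

Take $u=(0.21,0.75,0,0.54,0.25,0.19)$, which has norm less than 1. Its inner products with the twelve generators are at least the entries of
$$(v_{ij})=\begin{pmatrix}1.66&2.61&3.46\\3.21&4.16&5.01\\3.97&4.92&5.77\\4.62&5.57&6.42\end{pmatrix}.$$

We need the sum of $\prod1/v_{ij}$ over the ten lattice paths. It is computed by
$$D_{11}=1/v_{11},\qquad D_{ij}=(D_{i-1,j}+D_{i,j-1})/v_{ij},$$
with entries outside the array taken as zero. To five decimals,
$$(D_{ij})=\begin{pmatrix}0.60241&0.23081&0.06671\\0.18767&0.10059&0.03339\\0.04727&0.03005&0.01100\\0.01023&0.00723&0.00284\end{pmatrix},$$
and more precisely $D_{43}=0.002839\ldots$. By (11),
$$C_2\le\frac{96\cdot8\cdot0.00284}{120\pi^3}<0.000587 .$$

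This proves Lemma 7, and completes the proofs of Proposition 5 and Theorems 1 and 2. ∎

## 6. Proof of Corollary 3

Extend the graph to a cubic multigraph by adding edges and at most one vertex. Take a half-turn of width $w\le0.1336N+O(1)$.

*Bisection width.* Assign each vertex to the side containing the majority of its edges, as in Section 2. The resulting cuts have at most w edges. At most two vertices move in each step, and the sides eventually change places. So some cut is within $O(1)$ vertices of a bisection.

*Pathwidth.* We use the blockage theorem of [1]. It implies that a graph of pathwidth at least k has a family $\mathcal B$ of vertex sets containing exactly one of $X,X'$ for every separation $(X,X')$ with $|X\cap X'|\le k$.

Suppose the pathwidth is at least $w+2$, and take such a family. Let $V(\sigma)$ be the set of ends of the edges in $\sigma$. If $\sigma$ and $\sigma'=\sigma\cup\{e\}$ are adjacent in the half-turn, then both $(V(\sigma),V(\bar\sigma))$ and $(V(\sigma'),V(\bar\sigma))$ are separations of order at most $w+2$. Hence $V(\sigma)\in\mathcal B$ if and only if $V(\sigma')\in\mathcal B$.

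Following the half-turn, we conclude that $V(\sigma_0)\in\mathcal B$ if and only if $V(\bar\sigma_0)\in\mathcal B$. This is a contradiction. ∎

## References

1. D. Bienstock, N. Robertson, P. Seymour, R. Thomas. Quickly excluding a forest. *J. Combin. Theory B* 52, 1991.
2. N. Blum. A Boolean function requiring 3n network size. *Theoret. Comput. Sci.* 28, 1984.
3. E. Chattopadhyay, J.-J. Liao. Hardness against linear branching programs and more. CCC 2023.
4. E. Csóka, B. Gerencsér, V. Harangi, B. Virág. Invariant Gaussian processes and independent sets on regular graphs of large girth. *Random Structures Algorithms* 47, 2015.
5. M. Find, A. Golovnev, E. Hirsch, A. Kulikov. A better-than-3n lower bound for the circuit complexity of an explicit function. FOCS 2016.
6. F. Fomin, K. Høie. Pathwidth of cubic graphs and exact algorithms. *Inform. Process. Lett.* 97, 2006.
7. S. Gaspers. Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms. arXiv:2611.05146.
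8. S. Gaspers, G. Sorkin. Separate, Measure and Conquer: faster polynomial-space algorithms for Max 2-CSP and counting dominating sets. arXiv, 2014; ICALP 2015.
9. A. Golovnev, M. Gurumukhani. Sumset structure in local computation. arXiv:2609.22732.
10. K. Iwama, H. Morizumi. An explicit lower bound of 5n − o(n) for Boolean circuits. MFCS 2002.
11. J. Li, T. Yang. 3.1n − o(n) circuit lower bounds for explicit functions. STOC 2022.
12. X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. FOCS 2023; arXiv:2303.06802.
13. L. Lichev, D. Mitsche. On the minimum bisection of random 3-regular graphs. *Electron. J. Combin.* 30, 2023.
14. R. Lyons. Factors of IID on trees. *Combin. Probab. Comput.* 26, 2017.
15. Mishra, Santhanam. An explicit 4n − O(log n) size lower bound against general Boolean circuits. Preprint, 2026. Bound as reported by T. Yianni and S. Allahyar, arXiv:2611.30887.
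16. B. Monien, R. Preis. Upper bounds on the bisection width of 3- and 4-regular graphs. *J. Discrete Algorithms* 4, 2006.
17. A. Müller, M. Scarsini. Some remarks on the supermodular order. *J. Multivariate Anal.* 73, 2000.
18. N. Ruozzi. The Bethe partition function of log-supermodular graphical models. NIPS 2012.
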